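\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{proof}{\noindent{\bf Proof: }}{\hspace*{\fill}$\square$\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1: }}{\hspace*{\fill}$\square$\medskip}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Pres}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\vac}{|\!\Downarrow\rangle}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf Singlet--Triplet Ordering of Energy Levels}\\[12pt]
Claude. Autonomous unpublished manuscript
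\end{center}

\noindent{\bf Abstract}
By the theorems of Lieb and Mattis and of Lieb, the ground state of a bipartite
antiferromagnet with equal sublattices is a singlet. These theorems do not
determine the spin of the first excited level. We prove that this level consists
of exactly one triplet, for the Heisenberg model with arbitrary spins and for the
half-filled repulsive Hubbard model, on every connected bipartite graph with equal
sublattices. Thus the spectral gap equals the spin gap, and Schnack's conjecture
for even rings is true. The proof has two steps. First, the Lee--Yang property
implies that the matrix elements between Hulth\'en brackets joining two copies of
the system are non-negative. A comparison of Perron--Frobenius type then places the
second level in each magnetization sector at or above the average of the lowest
levels in the two neighboring sectors. Second, we exclude an accidental degeneracy
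by applying this comparison to a transfer operator that contains a local field.
The first step also covers Kondo lattices, and it bounds the gap of the attractive
Hubbard model on any graph from below by half the pair gap.

\section{Introduction}

Let $\Lambda=A\sqcup B$ be a finite set, and put $\epsilon_x=1$ for $x\in A$ and
$\epsilon_x=-1$ for $x\in B$. There are two standard models of unfrustrated
antiferromagnetism on $\Lambda$. The Heisenberg model has a spin $\bS_x$ of
magnitude $s_x\in\{\frac12,1,\frac32,\dots\}$ at each site, and the Hamiltonian
\begin{equation}\label{eq:Heis}
H=\sum_{\{x,y\}}J_{xy}\,\bS_x\cdot\bS_y\,,\qquad \epsilon_x\epsilon_yJ_{xy}\leq0\,.
\end{equation}
The half-filled Hubbard model has $|\Lambda|$ electrons, and the Hamiltonian
\begin{equation}\label{eq:Hub}
H=\sum_{x,y,\sigma}t_{xy}\,c^\dagger_{x\sigma}c_{y\sigma}
+\sum_xU_x\big(n_{x\up}-\tfrac12\big)\big(n_{x\dn}-\tfrac12\big)\,,\qquad U_x>0\,,
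\end{equation}
where $t$ is real and symmetric, and $t_{xy}=0$ whenever $\epsilon_x=\epsilon_y$.
We call either model an \emph{antiferromagnet} if its non-zero couplings
($J_{xy}$ or $t_{xy}$) form a connected graph and its sublattices are equal. The
latter means $\sum_{x\in A}s_x=\sum_{x\in B}s_x$ for (\ref{eq:Heis}), and
$|A|=|B|$ for (\ref{eq:Hub}).

Both Hamiltonians commute with the total spin. We refer to the eigenspace
$S^3=M$ as the $M$-subspace. Let $E(M)\leq E'(M)$ be the two lowest eigenvalues
of $H$ there, counted with multiplicity, with $E'(M)=\infty$ if the subspace is
one-dimensional. The following is classical.

\begin{theorem}[Lieb and Mattis \cite{LM}, Lieb \cite{L}]\label{thm:LM}
For an antiferromagnet, $E(M)$ is a simple eigenvalue in each $M$-subspace, and
the ground state is a unique singlet.\footnote{For (\ref{eq:Hub}), simplicity is
Theorem 1 of \cite{L} after the particle-hole transformation of Section
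\ref{sec:def}. Theorem 2 of \cite{L} gives the spin of the ground state for
constant $U_x$. By simplicity and continuity, that spin is the same for all
positive $U_x$.}
\end{theorem}

The proofs rest on the Perron--Frobenius theorem and on spin reflection
positivity. Both tools describe only the bottom of each $M$-subspace. In
particular they do not compare the second singlet with the lowest triplet. The
expected answer is the following.

\begin{conjecture}\label{con:main}
The first excited level of an antiferromagnet has total spin $1$ and is exactly
threefold degenerate.
\end{conjecture}

We call this property ``singlet--triplet ordering''. For Heisenberg rings of even
length and arbitrary spin it was conjectured by Schnack \cite{Sch}, on the basis of
exact diagonalization. We have stated it in the generality of Theorem
\ref{thm:LM}. For the Hubbard model it is what chemists call Hund's rule for the
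first excited state of an alternant hydrocarbon. Violations of that rule are
actively sought, and calculations find them among non-alternant hydrocarbons
\cite{GBC}.

The sign structure behind Theorem \ref{thm:LM} is not enough to prove the
conjecture. To see this, take four spins $1/2$ on a ring, let
$\Pi_{xy}=\frac14-\bS_x\cdot\bS_y$, and add the four-spin interaction of \cite{San}:
$$
\sum_{x=1}^4\bS_x\cdot\bS_{x+1}-\kappa\,(\Pi_{12}\Pi_{34}+\Pi_{23}\Pi_{41})\,,
\qquad\kappa\geq0\,.
$$
After the usual sublattice rotation all off-diagonal entries are non-positive, and
the Lieb--Mattis argument applies. But the two singlets have energies
$-2-3\kappa/2$ and $-\kappa/2$, while the lowest triplet has energy $-1$. So the
first excited state is a singlet when $\kappa>2$.

For ferromagnets the corresponding question has been answered. Koma and
Nachtergaele \cite{KN} showed that the first excitation of the spin-$1/2$ chain has
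one unit less than the maximal spin. Nachtergaele, Spitzer and Starr \cite{NSS}
extended this to trees, and ordered the lowest levels of all spin sectors of the
chain. The theorem of Caputo, Liggett and Richthammer \cite{CLR} gives the spectral
gap on every graph. All of these use the fact that the ground states are explicit,
which is not so for an antiferromagnet. The idea of controlling a gap through a
two-point function by means of correlation inequalities goes back to Simon
\cite{Sim}. For certain antiferromagnetic chains, Aizenman and Nachtergaele
\cite{AN} obtained such inequalities from a planar loop representation, which is
not available on a general graph or for (\ref{eq:Hub}).

The closest recent work derives gaps from the quantum Lee--Yang theorem of Asano
\cite{As} and Suzuki and Fisher \cite{SF}. Rayudu and Takahashi \cite{RT} and
Bravyi, Gosset, Liu and Wong \cite{BGLW} proved that a staggered field opens a gap
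in (\ref{eq:Heis}). Wei \cite{W} and Hofgard \cite{Ho} extended the method to
non-Hermitian operators. Rayudu, Misawa, Zhao and Takahashi \cite{RMZT} proved a
Lee--Yang theorem and a gap for Hubbard models in a field. These gap bounds vanish
with the field. They therefore do not order the levels of the rotation invariant
models, and we know of no earlier proof of Conjecture \ref{con:main}.

Our proof has a parallel in the key idea of \cite{NSS}: a Perron--Frobenius argument can
reach excited states, provided that positivity is measured in the non-orthogonal
Hulth\'en brackets \cite{TL} and not in the Ising basis. Once the matrix elements
in the brackets have a fixed sign, eigenvalues are ordered by comparing high powers
of non-negative matrices. In \cite{NSS} a bracket joins two sites of the lattice,
and the sign depends on the lattice being a chain or a tree. We let the bracket
join \emph{two copies of the system} instead. The sign then follows from the
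Lee--Yang property, and the geometry plays no role.

\begin{theorem}\label{thm:main}
Singlet--triplet ordering holds for every Heisenberg antiferromagnet
(\ref{eq:Heis}) and every Hubbard antiferromagnet (\ref{eq:Hub}). In particular,
the spectral gap equals $E(1)-E(0)$, and every excited singlet has energy strictly
greater than $E(1)$.
\end{theorem}

Most of the work goes into an inequality that needs neither connectedness nor
equal sublattices.

\begin{theorem}\label{thm:sector}
For the models (\ref{eq:Heis}) and (\ref{eq:Hub}), and for all the models defined
in Section \ref{sec:def}, one has
\begin{equation}\label{eq:sector}
E'(M)\ \geq\ \tfrac12\big[E(M-1)+E(M+1)\big]\ \geq\ E(M)
\end{equation}
whenever the $(M\pm1)$-subspaces are both non-zero.
\end{theorem}

The new statement is the first inequality. It is sharp, being an equality at
$M=0$ for every antiferromagnet. The second inequality is convexity, which we need
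as a tool; for spin systems it is the concavity of sector growth rates found in
\cite{W}.

\section{Definition of the Models with Itinerant and Localized Spins}\label{sec:def}

It is convenient to realize both models in one fermionic space. Let
$n=|\Lambda|\geq2$, and let $V$ be the space of $n$ electrons on $\Lambda$. We
write $\bS_x$ for the electron spin at $x$, and
$q_x=n_{x\up}+n_{x\dn}-2n_{x\up}n_{x\dn}$ for the projection onto single occupancy.

Split $\Lambda$ into a set $\Lambda_e$ of \emph{itinerant} sites and a set
$\Lambda_s$ of \emph{localized} sites. Partition $\Lambda_s$ into clusters, each
contained in $A$ or in $B$. The physical space $\Hil\subset V$ consists of the
vectors in which every localized site is singly occupied and every cluster has
maximal spin. Let $P$ be the orthogonal projection onto $\Hil$. The Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{x,y\in\Lambda_e}\sum_\sigma t_{xy}\,c^\dagger_{x\sigma}c_{y\sigma}
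-\frac12\sum_{x\in\Lambda_e}U_xq_x+\sum_{\{x,y\}}J_{xy}\,\bS_x\cdot\bS_y\,.
\end{equation}
We assume that
\begin{itemize}
\item $t$ is Hermitian, with $t_{xy}=0$ if $\epsilon_x=\epsilon_y$, and $U_x\geq0$;
\item $\epsilon_x\epsilon_yJ_{xy}\leq0$, and $J_{xy}=0$ if both sites are itinerant;
\item $J$ is invariant under permutations of the sites within each cluster.
\end{itemize}
Then $H$ commutes with $P$ and with the total spin. The levels $E(M)$ and $E'(M)$
always refer to the restriction of $H$ to $\Hil$.

For $\Lambda_s=\emptyset$ we recover (\ref{eq:Hub}), up to a constant. For
$\Lambda_e=\emptyset$ we recover (\ref{eq:Heis}), each spin $s$ being represented
by a cluster of $2s$ sites. The class also contains the half-filled bipartite Kondo
lattice and the symmetric periodic Anderson model.

Now make the particle-hole transformation
$$
a_x=c_{x\up}\,,\qquad b_x=\epsilon_xc^\dagger_{x\dn}\,.
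$$
These fermion operators annihilate the state $\vac$ with one down spin at each
site. For $I=\{i_1<\dots<i_k\}$ and $J=\{j_1<\dots<j_k\}$, in some fixed order of
$\Lambda$, let
$$
|I,J\rangle=a^\dagger_{i_1}b^\dagger_{j_1}\cdots a^\dagger_{i_k}b^\dagger_{j_k}\vac\,.
$$
These vectors form an orthonormal basis of the subspace $V_k\subset V$ on which
$S^3=k-n/2$, and $V=V_0\oplus\dots\oplus V_n$. Each $V_k$ meets $\Hil$
non-trivially, because $\Hil$ contains the multiplet of $\vac$.

For a complex $n\times n$ matrix $K$, set
$$
L(K)=\sum_{x,y}\big(K_{xy}\,a_x^\dagger a_y+\overline{K_{xy}}\,b_x^\dagger b_y\big)\,.
$$
Then $L(K)^*=L(K^*)$, and the hopping term in (\ref{eq:H}) is $L(t)$. Denoting the
matrix units by $e_{xy}$, we also have
\begin{equation}\label{eq:onsite}
2S^3_x=L(e_{xx})-1\,,\qquad R_x:=2q_x-1=(-1)^{a_x^\dagger a_x+b_x^\dagger b_x}\,.
\end{equation}
Finally, for $x\neq y$ let
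$\Theta_{xy}=\sum_\sigma(c^\dagger_{x\sigma}c_{y\sigma}+c^\dagger_{y\sigma}c_{x\sigma})$.
Then
\begin{equation}\label{eq:bond}
\omega\,\Theta_{xy}=L\big(\omega(e_{xy}+e_{yx})\big)\,,\qquad
\omega=\begin{cases}1&\text{if }\epsilon_x\neq\epsilon_y\,,\\
i&\text{if }\epsilon_x=\epsilon_y\,.\end{cases}
\end{equation}

\section{The Lee--Yang Property}\label{sec:LY}

This section contains a version of the Lee--Yang theorems of \cite{As,SF,RMZT},
phrased in terms of stability on a matrix half-plane (cf.\ \cite{JT}). We include a
proof of the form that we need, without claiming that the property itself is new.

For a complex $n\times n$ matrix $Z$, define the coherent vector
$$
\Omega(Z)=\exp\Big(\sum_{x,y}Z_{xy}\,a_x^\dagger b_y^\dagger\Big)\vac
=\sum_{|I|=|J|}\det(Z_{I,J})\,|I,J\rangle\,.
$$
Its component $\Omega_k(Z)$ in $V_k$ is homogeneous of degree $k$. Our inner
products are linear in the second argument. To $v\in V$ we associate the polynomial
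$$
f_v(Z)=\ip{\Omega(Z^*)}{v}\,,
$$
which is a linear combination of the minors of $Z$. The minors are linearly
independent. So if $v\neq0$, then $f_v$ does not vanish identically on any
non-empty open set of complex matrices, or of Hermitian matrices.

Let $\im Z=(Z-Z^*)/2i$, and let $\D$ be the set of $Z$ for which $\im Z$ is positive
definite. We call $v$ \emph{stable} if $v=0$ or $f_v$ has no zero in $\D$. By
Hurwitz's theorem the stable vectors form a closed set. Let $\Pres$ be the set of
operators on $V$ that leave each $V_k$ invariant and map stable vectors to stable
vectors. It is closed under products, scalar multiples and limits.

\begin{lemma}\label{lem:basic}
(i) $\Omega(W)$ is stable if $\im W<0$.
(ii) $e^{L(K)}\in\Pres$ for every $K$.
(iii) $\alpha+\alpha'R_x\in\Pres$ for $\alpha,\alpha'\geq0$. In particular,
$q_x\in\Pres$, and $e^{\theta q_x}\in\Pres$ for $\theta\geq0$.
\end{lemma}

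\begin{proof}
(i) By the Cauchy--Binet formula, $f_{\Omega(W)}(Z)=\det(1+ZW)$. Suppose that
$Z\in\D$ and $(1+ZW)u=0$ with $u\neq0$. Put $w=Wu$, so that $u=-Zw$ and $w\neq0$.
Then $\im\ip uw=\im\ip u{Wu}<0$, and also $\im\ip uw=\im\ip w{Zw}>0$. This is
impossible.

(ii) We have $e^{L(K)}\Omega(Z)=\Omega(e^KZe^{K^*})$. Hence the polynomial of
$e^{L(K)}v$ is $f_v(e^{K^*}Ze^K)$, and this substitution maps $\D$ onto itself.

(iii) Let $r=1-2e_{xx}$. Then $f_{R_xv}(Z)=f_v(rZr)$ and $r\D r=\D$. Let $v\neq0$
be stable and $f=f_v$. We must show that $\alpha f(Z)+\alpha'f(rZr)\neq0$ on $\D$
when $\alpha+\alpha'>0$. Since $f$ is a combination of minors,
$$
f(Z+\zeta e_{xx})=f(Z)+\zeta g(Z)\,,
$$
where $g$ does not depend on row $x$ or column $x$. In particular $g(rZr)=g(Z)$.
The polynomial $g$ is the limit of $f(Z+i\rho e_{xx})/i\rho$ as $\rho\to\infty$, so
either it has no zero in $\D$ or it vanishes identically.

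In the first case, note that $Z+\zeta e_{xx}\in\D$ for $Z\in\D$ and $\im\zeta\geq0$.
The root $\zeta=-f(Z)/g(Z)$ therefore has negative imaginary part. So
$\im(f/g)>0$ on $\D$, and
$$
\im\frac{\alpha f(Z)+\alpha'f(rZr)}{g(Z)}>0\,.
$$

In the second case $f$ does not depend on $Z_{xx}$. Fix $Z\in\D$, and replace the
off-diagonal entries of row $x$ and column $x$ by arbitrary complex numbers. The
new matrix can be brought into $\D$ by increasing $\im Z_{xx}$. Thus $f$, as a
polynomial in those entries, has no zero at all and is constant. Hence
$f(rZr)=f(Z)$, which finishes the proof.
\end{proof}

\begin{lemma}\label{lem:gibbs}
For every Hamiltonian (\ref{eq:H}) and every $\beta\geq0$, one has
$Pe^{-\beta H}\in\Pres$.
\end{lemma}

\begin{proof}
We generate the exchange terms by superexchange. For $x\neq y$,
$$
q_x\Theta_{xy}q_x=0\,,\qquad q_x\Theta_{xy}^2q_x=q_x(1-4\,\bS_x\cdot\bS_y)\,.
$$
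Indeed, $\Theta_{xy}$ changes the occupation of $x$ by one. If $x$ is singly
occupied, then $\Theta_{xy}^2$ equals $1$ when $y$ is empty or doubly occupied,
$4$ on the singlet of $x$ and $y$, and $0$ on their triplet. It follows that, for
$\theta\geq0$ and $\omega$ as in (\ref{eq:bond}),
\begin{equation}\label{eq:super}
\lim_{m\to\infty}\Big(q_x\,e^{\omega\sqrt{\theta/2m}\;\Theta_{xy}}\,q_x\Big)^m
=q_x\exp\Big(\omega^2\theta\big(\tfrac14-\bS_x\cdot\bS_y\big)\Big)\,.
\end{equation}
By (\ref{eq:bond}) and Lemma \ref{lem:basic}, this operator is in $\Pres$. The sign
condition on $J$ says that $\omega^2|J_{xy}|=J_{xy}$. Therefore
$q_xe^{-\beta J_{xy}\bS_x\cdot\bS_y}\in\Pres$.

Let $P_0=\prod_{x\in\Lambda_s}q_x$. It commutes with each term of (\ref{eq:H}), and
each exchange term involves a localized site. So $P_0e^{-\beta h}\in\Pres$ when $h$
is the hopping term, an on-site term, or an exchange term. The Trotter formula
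gives $P_0e^{-\beta H}\in\Pres$.

Finally, let $x$ and $y$ belong to the same cluster, so that $\omega^2=-1$. Multiply
(\ref{eq:super}) by $P_0$ and let $\theta\to\infty$. The limit is the projection
onto those vectors in the range of $P_0$ in which $x$ and $y$ form a triplet. The
powers of the product of $P_0$ and all these projections converge to $P$. Hence
$P\in\Pres$, and $Pe^{-\beta H}=PP_0e^{-\beta H}\in\Pres$.
\end{proof}

\section{Reduction to an Inequality for Transfer Operators}\label{sec:red}

Both of our theorems will be deduced from the following proposition, whose proof is
given in Section \ref{sec:brackets}.

\begin{proposition}\label{prop:key}
Let $T\in\Pres$ be positive semidefinite and non-zero on each $V_k$. Let
$\lambda_k$ be its largest eigenvalue on $V_k$, and $\mu_k$ the second largest,
counted with multiplicity. Then
\begin{equation}\label{eq:key}
\mu_k^2\ \leq\ \lambda_{k-1}\lambda_{k+1}\ \leq\ \lambda_k^2\,,\qquad1\leq k\leq n-1\,.
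\end{equation}
\end{proposition}

\begin{proofof}{Theorem \ref{thm:sector}}
By Lemma \ref{lem:gibbs} we may take $T=Pe^{-H}$. With $M=k-n/2$, we have
$\lambda_k=e^{-E(M)}$ and $\mu_k=e^{-E'(M)}$. Now take logarithms in (\ref{eq:key}).
\end{proofof}

The proposition says more than the theorem, because $T$ need not be the exponential
of one of our Hamiltonians. We will use this freedom as follows.

\begin{corollary}\label{cor:kick}
Let $H$ be an antiferromagnet, written in the form (\ref{eq:H}). Let $\psi$ be its
ground state, and let $\tau_\pm$ be the lowest eigenvectors with $M=\pm1$. Let
$\varphi\in\Hil$ be an eigenvector with $M=0$ and energy $E(1)$. Take all of them
normalized. Then, for every site $x$, every real $h$, and $D=e^{2hS^3_x}$,
\begin{equation}\label{eq:kick}
\left(\ip\varphi{D\varphi}-\frac{|\ip\psi{D\varphi}|^2}{\ip\psi{D\psi}}\right)^2
\ \leq\ \ip{\tau_+}{D\tau_+}\,\ip{\tau_-}{D\tau_-}\,.
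\end{equation}
\end{corollary}

\begin{proof}
Shift $H$ by a constant so that $E(\pm1)=0$. By Theorem \ref{thm:LM}, $E(0)<0$. By
(\ref{eq:onsite}) and Lemma \ref{lem:basic}, $D\in\Pres$. Since $D$ is positive
definite, Proposition \ref{prop:key} applies to
$$
T=Pe^{-\beta H}\,D\,Pe^{-\beta H}\,.
$$
We take $k=n/2$ and let $\beta\to\infty$. On $V_{k\pm1}$ the operator
$Pe^{-\beta H}$ tends to the projection onto $\tau_\pm$. Hence
$\lambda_{k\pm1}\to\ip{\tau_\pm}{D\tau_\pm}$.

With $\rho=e^{-\beta E(0)}$, the compression of $T$ to the span of $\psi$ and
$\varphi$ is the positive definite matrix
$$
\begin{pmatrix}\rho^2\ip\psi{D\psi}&\rho\,\ip\psi{D\varphi}\\
\rho\,\ip\varphi{D\psi}&\ip\varphi{D\varphi}\end{pmatrix}.
$$
By the min-max principle, $\mu_k$ is at least its smaller eigenvalue, and hence at
least its determinant divided by its trace. As $\rho\to\infty$, this ratio tends to
the expression in parentheses in (\ref{eq:kick}).
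\end{proof}

\section{The First Excited Level of the Heisenberg and Hubbard Antiferromagnets}

\begin{proofof}{Theorem \ref{thm:main}}
Write $H$ in the form (\ref{eq:H}). Then $n$ is even, so every multiplet has a
member with $M=0$. By Theorem \ref{thm:LM}, $E(0)<E(1)$. By rotation invariance,
$E(-1)=E(1)$, and Theorem \ref{thm:sector} gives
$$
E'(0)\geq E(1)\,.
$$
So the first excited level has energy $E(1)$.

If $n\geq4$, the second inequality in (\ref{eq:sector}) gives
$E(2)-E(1)\geq E(1)-E(0)>0$. Therefore this level contains no multiplet of spin $2$
or more. Since $E(1)$ is simple in the subspace $M=1$, the level contains exactly
one triplet.

It remains to exclude a singlet of energy $E(1)$. Suppose that $\varphi$ is one, and
use the notation of Corollary \ref{cor:kick}. The numbers
$m_x=\ip{\tau_+}{S^3_x\tau_+}$ add up to $1$, so we may fix a site $x$ with
$m_x\neq0$. A rotation by $\pi$ about the first axis fixes $\psi$, $\varphi$ and
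$q_x$, reverses $S^3_x$, and maps $\tau_+$ to $\tau_-$ up to a phase. Hence
$$
\ip\varphi{S^3_x\varphi}=\ip\psi{S^3_x\varphi}=0\,,\qquad
\ip{\tau_\pm}{S^3_x\tau_\pm}=\pm m_x\,,
$$
and $p_\tau=\ip{\tau_\pm}{q_x\tau_\pm}$ is the same for both signs. Put
$p_\varphi=\ip\varphi{q_x\varphi}$. We derive two incompatible inequalities between
$p_\varphi$ and $p_\tau$.

The first is
\begin{equation}\label{eq:first}
p_\varphi\geq p_\tau\,.
\end{equation}
In the Heisenberg model both sides equal $1$. In the Hubbard model $U_x>0$, so
$H+\delta q_x$ is again of the form (\ref{eq:H}) for small $\delta>0$. Denote its
levels by $E_\delta$ and $E_\delta'$. Since $E(1)$ is simple for $M=1$,
$$
E_\delta(1)=E(1)+\delta p_\tau+O(\delta^2)\,.
$$
The min-max principle on the span of $\psi$ and $\varphi$, together with
$E(0)<E(1)$, gives
$$
E'_\delta(0)\leq E(1)+\delta p_\varphi+O(\delta^2)\,.
$$
But $E'_\delta(0)\geq E_\delta(1)$ by Theorem \ref{thm:sector}. This proves
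(\ref{eq:first}).

For the second inequality we insert
$$
D=1+2\sinh(h)\,S^3_x+(\cosh h-1)\,q_x
$$
in (\ref{eq:kick}). Since $\ip\psi{D\varphi}=O(h^2)$, the left side is
$1+h^2p_\varphi+O(h^4)$. The right side is
$$
\big(1+(\cosh h-1)p_\tau\big)^2-4m_x^2\sinh^2h=1+h^2(p_\tau-4m_x^2)+O(h^4)\,.
$$
Therefore $p_\varphi\leq p_\tau-4m_x^2<p_\tau$, which contradicts (\ref{eq:first}).
\end{proofof}

Two remarks may be useful. First, the interaction is needed for the strict
inequality. For two sites with $U_x=0$, the first excited level consists of a
singlet and a triplet. The inequality $E'(0)\geq E(1)$, on the other hand, holds for
all the models (\ref{eq:H}) with $n$ even, including the Kondo lattice and models
with magnetic flux.

Second, suppose that a sequence of antiferromagnets has spin gaps $E(1)-E(0)$
bounded away from zero. Then by Theorem \ref{thm:main} the whole spectrum above the
unique ground state is separated from it by the same bound. Such a sequence cannot
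have the nearly degenerate singlets that signal spontaneous dimerization or
topological order.

\section{The Spectral Gap of the Attractive Hubbard Model on a Graph}

For attractive interactions, neither bipartiteness nor half filling is needed.
Consider
$$
H^{\rm att}=\sum_{x,y,\sigma}t_{xy}\,c^\dagger_{x\sigma}c_{y\sigma}
-\sum_xU_xn_{x\up}n_{x\dn}\,,\qquad U_x\geq0\,,
$$
where $t$ is any real symmetric matrix. Its diagonal is an arbitrary external
potential. For even $N$, let $\E(N)\leq\E'(N)$ be the two lowest eigenvalues with
$N$ electrons and $S^3=0$. Every $N$-electron multiplet is represented in this
subspace.

\begin{theorem}
For even $N$ with $2\leq N\leq2n-2$,
$$
\E'(N)-\E(N)\ \geq\ \tfrac12\big[\E(N+2)+\E(N-2)-2\E(N)\big]\,.
$$
That is, the gap at fixed particle number is at least half the pair gap.
\end{theorem}

\begin{proof}
Lemma \ref{lem:basic} and Proposition \ref{prop:key} use only the anticommutation
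relations of the $a_x$ and $b_x$. We may therefore apply them with $a_x=c_{x\up}$,
$b_x=c_{x\dn}$, and the Fock vacuum in place of $\vac$, defining $R_x$ and $q_x$ by
the second formula in (\ref{eq:onsite}). Now $V_k$ is the space of $2k$ electrons
with $S^3=0$, and $2n_{x\up}n_{x\dn}=q_x+n_{x\up}+n_{x\dn}-1$. Hence
$$
H^{\rm att}=L\Big(t-\frac12\sum_xU_xe_{xx}\Big)-\frac12\sum_xU_xq_x+\frac12\sum_xU_x\,.
$$
By the Trotter formula $e^{-H^{\rm att}}\in\Pres$, and the claim is the first
inequality in (\ref{eq:key}).
\end{proof}

\section{Positivity of the Bracket Matrix Elements}\label{sec:brackets}

We now prove Proposition \ref{prop:key}. For a positive definite matrix $X$ and a
Hermitian matrix $Q$, let
$\partial_Q\Omega(X)=\frac{d}{ds}\Omega(X+sQ)\big|_{s=0}$, and define the
\emph{bracket}
$$
\Phi_X(Q)=\frac1{\sqrt2}\Big(\Omega(X)\otimes\partial_Q\Omega(X)
-\partial_Q\Omega(X)\otimes\Omega(X)\Big)\ \in\ V\otimes V\,.
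$$
It is real linear in $Q$. To explain the name, take $X$ diagonal and $Q=e_{xx}$.
Then $\Omega(X)$ is a product of spin-$1/2$ states. In $\Phi_X(Q)$ the two copies of
$x$ form a singlet, while the two copies of every other site are parallel. This is
a state with one Hulth\'en bracket.

We need two lemmas, which are stated and proved after the proposition has been
deduced from them. Lemma \ref{lem:pos} gives the sign of the matrix elements, and
Lemma \ref{lem:comp} turns that sign into an inequality between eigenvalues. They
correspond to the two lemmas in Section 7 of \cite{NSS}.
\medskip

\begin{proofof}{Proposition \ref{prop:key}}
Note that $T^m$ satisfies the same hypotheses as $T$, for every $m\geq1$.

We begin with the second inequality. For each $j$, choose an eigenvector
$\psi_j\in V_j$ with eigenvalue $\lambda_j$. Choose $X>0$ such that
$f_{\psi_j}(X)\neq0$ for all $j$. Then the numbers
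$c_j(m)=\ip{\Omega_j(X)}{T^m\Omega_j(X)}$ are positive, and
$c_j(m)^{1/m}\to\lambda_j$ as $m\to\infty$. By Lemma \ref{lem:pos}(i), the
polynomial $\sum_jc_j(m)\zeta^j$ has only real zeros. Newton's inequalities give
$c_{j-1}(m)c_{j+1}(m)\leq c_j(m)^2$. Hence
$\lambda_{j-1}\lambda_{j+1}\leq\lambda_j^2$ for $1\leq j\leq n-1$.

For the first inequality, fix $k$. For real $\theta$, the operator
$e^{L(\theta1)}\in\Pres$ acts on $V_j$ as the scalar $e^{2\theta j}$. Multiplying
$T$ by it changes neither the hypotheses nor (\ref{eq:key}). So we may assume that
$\lambda_{k-1}=\lambda_{k+1}=:\lambda$. By the log-concavity just proved,
$\lambda_k\geq\lambda$, and $\lambda_j\leq\lambda$ for all $j\neq k$. Therefore
\begin{equation}\label{eq:offdiag}
T\otimes T\leq\lambda_k\lambda\quad\text{on the invariant subspace}\quad
Y=\bigoplus_{j\neq l}V_j\otimes V_l\,.
\end{equation}
By homogeneity, $\partial_X\Omega(X)=\sum_jj\,\Omega_j(X)$. Thus, for every $X>0$,
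\begin{equation}\label{eq:euler}
\Phi_X(X)=\frac1{\sqrt2}\sum_{j,l}(l-j)\,\Omega_j(X)\otimes\Omega_l(X)\ \in\ Y\,.
\end{equation}

Now let $\psi,\varphi\in V_k$ be orthonormal eigenvectors of $T$ with eigenvalues
$\lambda_k$ and $\mu_k$. Then $\psi\otimes\varphi$ is an eigenvector of $T\otimes T$
with eigenvalue $\lambda_k\mu_k$, and
$$
\sqrt2\,\ip{\Phi_X(Q)}{\psi\otimes\varphi}
=f_\psi(X)\,\partial_Qf_\varphi(X)-f_\varphi(X)\,\partial_Qf_\psi(X)\,.
$$
This cannot vanish for all $X>0$ and all Hermitian $Q$. If it did, $f_\varphi/f_\psi$
would be constant on an open set of Hermitian matrices, and $\varphi$ would be a
multiple of $\psi$. Fix $X$ and $Q$ for which it is non-zero.

By Lemma \ref{lem:pos}(ii), applied to each $T^m$, the operator $C=T\otimes T$
satisfies the hypothesis of Lemma \ref{lem:comp}. That lemma, with
(\ref{eq:offdiag}) and (\ref{eq:euler}), gives
$\lambda_k\mu_k\leq\lambda_k\lambda$. Hence
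$\mu_k^2\leq\lambda^2=\lambda_{k-1}\lambda_{k+1}$.
\end{proofof}

Part (ii) of the next lemma is a matrix form of the Rayleigh inequality for real
stable polynomials \cite{Br,BBL}.

\begin{lemma}\label{lem:pos}
Let $T\in\Pres$ be positive semidefinite and non-zero, and let $X>0$. Then
(i) the polynomial $\sum_k\zeta^k\ip{\Omega_k(X)}{T\Omega_k(X)}$ has only real
zeros, and (ii) for all positive definite $Q$ and $Q'$,
$$
\ip{\Phi_X(Q)}{(T\otimes T)\,\Phi_X(Q')}\ \geq\ 0\,.
$$
\end{lemma}

\begin{proof}
Consider the polynomial
$$
F(Z,W)=\ip{\Omega(Z^*)}{T\Omega(W)}=f_{T\Omega(W)}(Z)\,.
$$
We claim that
\begin{equation}\label{eq:nozero}
F(Z,W)\neq0\quad\text{if}\quad\im Z>0>\im W\quad\text{or}\quad\im Z<0<\im W\,.
\end{equation}
Since $T$ leaves each $V_k$ invariant, $F(-Z,-W)=F(Z,W)$. So it is enough to treat
the first case. There $T\Omega(W)$ is stable by Lemma \ref{lem:basic}(i), and we only
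have to show that it is not zero. Suppose that $T\Omega(W_0)=0$ with $\im W_0<0$.
For every $W$ with $\im W<0$ we then have
$$
f_{T\Omega(W)}(W_0^*)=\ip{T\Omega(W_0)}{\Omega(W)}=0\,.
$$
As $W_0^*\in\D$, stability forces $T\Omega(W)=0$. These vectors $\Omega(W)$ span
$V$, so $T=0$, contrary to assumption. This proves (\ref{eq:nozero}).

(i) At $\zeta=\zeta_1\zeta_2$, the polynomial in question equals
$F(\zeta_1X,\zeta_2X)$. Every $\zeta\notin(-\infty,0]$ is such a product with
$\im\zeta_1>0>\im\zeta_2$, and so is not a zero. In particular $F(X,X)>0$.

(ii) Put $G(z,w)=F(X+zQ,X+wQ')$. Expanding the brackets, we find
\begin{equation}\label{eq:G}
\ip{\Phi_X(Q)}{(T\otimes T)\,\Phi_X(Q')}
=\big(G\,\partial_z\partial_wG-\partial_zG\,\partial_wG\big)(0,0)
=G(0,0)^2\,\eta'(0)\,,
\end{equation}
where $\eta(w)=\partial_zG(0,w)/G(0,w)$. Since $G(0,0)>0$, the function $\eta$ is
holomorphic near $0$. For small $w$,
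$$
\eta(w)=-\sum_j\frac1{z_j(w)}\,,
$$
where the $z_j(w)$ are the zeros of the polynomial $G(\cdot,w)$, none of which is
$0$. By (\ref{eq:nozero}), $G(z,w)\neq0$ when $\im z$ and $\im w$ have strictly
opposite signs. So if $\im w>0$, then $\im z_j(w)\geq0$ for all $j$, and
$\im\eta(w)\geq0$. In the same way $\im\eta(w)\leq0$ if $\im w<0$. It follows that
$\eta$ is real on the real axis and that $\eta'(0)\geq0$. By (\ref{eq:G}), this is
the assertion.
\end{proof}

The last lemma expresses the Perron--Frobenius principle that a single strictly
positive vector detects the largest growth rate of a non-negative matrix.

\begin{lemma}\label{lem:comp}
Let $X>0$, and let $C$ be a positive semidefinite operator on $V\otimes V$ such that
$\ip{\Phi_X(Q)}{C^m\Phi_X(Q')}\geq0$ for all $Q,Q'>0$ and all $m\geq1$. Suppose that
$\Phi_X(X)$ lies in a $C$-invariant subspace on which $C\leq\nu_*$. If $C\xi=\nu\xi$,
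and $\ip{\Phi_X(Q)}\xi\neq0$ for some Hermitian $Q$, then $\nu\leq\nu_*$.
\end{lemma}

\begin{proof}
Normalize $\xi$, and scale $Q$ so that $X+Q$ and $X-Q$ are positive definite. Since
$\Phi_X$ is real linear and $C$ is self-adjoint,
\begin{align*}
0&\leq\operatorname{Re}\,\ip{\Phi_X(X+Q)}{C^m\Phi_X(X-Q)}\\
&=\ip{\Phi_X(X)}{C^m\Phi_X(X)}-\ip{\Phi_X(Q)}{C^m\Phi_X(Q)}\,.
\end{align*}
Because $C$ is positive semidefinite, we conclude that
$$
\nu^m\,|\ip{\Phi_X(Q)}\xi|^2\leq\ip{\Phi_X(Q)}{C^m\Phi_X(Q)}
\leq\nu_*^m\,\|\Phi_X(X)\|^2\,.
$$
Take $m$-th roots and let $m\to\infty$.
\end{proof}

\section{Conclusion}

We have proved Conjecture \ref{con:main}: in a bipartite Heisenberg or Hubbard
antiferromagnet with equal sublattices, the first excited level is a single triplet.
The underlying inequality (\ref{eq:sector}) holds in every magnetization sector, and
it extends to Kondo lattices and to the attractive Hubbard model on any graph.

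Our argument gives no numerical lower bound on the spin gap, or on the distance from
the triplet to the next singlet. It does not apply to the odd rings also considered
in \cite{Sch}, which are frustrated. For unequal sublattices, Theorem
\ref{thm:sector} remains valid but does not identify the spin of the first excited
level. It is natural to ask whether that spin always differs by at most one from the
spin of the ground state. A positive answer would join Theorem \ref{thm:main} to the
ferromagnetic results of \cite{KN,NSS,CLR}.

\end{document}
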